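\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=60pt]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\D{{\mathcal D}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title[Displacement tails on the 2D randomly oriented Manhattan lattice]{Displacement tails of random walks on the two-dimensional randomly oriented Manhattan lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Orient each horizontal and vertical line of $\Z^2$ by an independent fair coin, and let a walker follow these orientations. We determine the tail of its displacement, up to constants in the exponent, from the scale $t^{2/3}$ up to the ballistic scale. After averaging over the orientations, the probability of a displacement larger than $\xi t^{2/3}$ lies between $e^{-C\xi}$ and $Ce^{-c\xi}$. This disproves the tail $\exp(-\xi^3)$ predicted by Bouchaud, Georges, Koplik, Provata and Redner (1990). In a typical fixed environment, the logarithm of the same probability is of order $-\xi^3/(\log\xi)^2$. The proofs rest on a coercivity estimate of sharp order, which we deduce from the geometry of the level sets of additive Brownian motion.
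\end{abstract}
\keywords{random walks in random environment, superdiffusivity, large deviations}
\subjclass{60K37, 60K50, 60F10}

\maketitle
\tableofcontents

\section{Introduction}

Transport by a random incompressible flow becomes superdiffusive when the correlations of the flow decay slowly enough. The randomly oriented Manhattan lattice, proposed by Redner \cite{R1989}, is among the simplest isotropic models of this effect. In dimensions $d\ge4$ the walk on it obeys a central limit theorem \cite{KT2017}. Dimension three is critical. There Nguyen \cite{N2026} proved that the diffusion coefficient grows like $\sqrt{\log t}$, in the Tauberian sense and up to powers of $\log\log t$. The planar model is far from critical. Ledger, T\'oth and Valk\'o \cite{LTV2018} placed the Laplace transform of its mean squared displacement between those of $t^{5/4}$ and $t^{3/2}$, up to constants. Bou-Rabee and Peres \cite{BP2026} recently proved that the walk is transient.

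We now define the planar model. Let $\omega=(\omega_1(k),\omega_2(k))_{k\in\Z}$ be independent uniform signs. From $(x,y)\in\Z^2$ the walk $(X_t)_{t\ge0}$ jumps at rate one to each of
\[
(x+\omega_1(y),y)\qquad\text{and}\qquad(x,y+\omega_2(x)).
\]
We write $P^\omega_z$ and $E^\omega_z$ for its \textbf{quenched} law and expectation when it starts at $z$. The \textbf{annealed} law $\P$ governs both $\omega$ and the walk started at the origin. The environment seen from the walker is stationary, so $X$ has stationary increments under $\P$.

The physics literature makes two predictions for this model \cite{R1989,BGKPR1990}. The first is that $X_t$ lives on the scale $t^{2/3}$. The second concerns the shape of its law on that scale. According to Bouchaud, Georges, Koplik, Provata and Redner \cite{BGKPR1990}, the averaged law of $|X_t|/t^{2/3}$ has a non-Gaussian tail $\exp(-\xi^\delta)$, with shape exponent $\delta=(1-2/3)^{-1}=3$.

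Our main result shows that the shape exponent is $1$. The tail is thus heavier than Gaussian, although it was predicted to be lighter.

\begin{theorem}\label{thm.annealed}
There exist $c,C\in(0,\infty)$ such that for all $t\ge1$ and $1\le\xi\le ct^{1/3}$,
\[
e^{-C\xi}\le\P\big(|X_t|\ge\xi t^{2/3}\big)\le\P\Big(\sup_{s\le t}|X_s|\ge\xi t^{2/3}\Big)\le Ce^{-c\xi}.
\]
The last inequality holds for all $t\ge1$ and $\xi\ge1$.
\end{theorem}

The exponent $3$ does appear when the environment is frozen, but with a logarithmic correction.

\begin{theorem}\label{thm.quenched}
There exist $c,C\in(0,\infty)$ such that the probability of the event
\[
\exp\Big(-\frac{C\xi^3}{(\log\xi)^2}\Big)\le P^\omega_0\big(|X_t|\ge\xi t^{2/3}\big)\le\exp\Big(-\frac{c\,\xi^3}{(\log\xi)^2}\Big)
\]
tends to one as $\xi\to\infty$, uniformly in $t\ge(\xi/c)^3$.
\end{theorem}

\begin{remark}
Theorem \ref{thm.annealed} implies that
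\[
\E[|X_t|^p]^{1/p}\asymp p\,t^{2/3}\qquad\text{for }1\le p\le ct^{1/3},
\]
where $p=2$ gives the order conjectured in \cite{LTV2018}. It also shows that the laws of $X_t/t^{2/3}$, $t\ge1$, are tight, and that every limit point as $t\to\infty$ has exponential tails. For a small fixed speed $v$, the event $\{|X_t|\ge vt\}$ has annealed cost of order $vt^{1/3}$ and quenched cost of order $v^3t/(\log t)^2$. We do not prove that the constants in the exponents converge.
\end{remark}

The following heuristic explains both theorems. Put $v=\xi t^{-1/3}$. A band of $M/v^2$ rows has mean orientation $v$ with probability about $e^{-M}$. A walker carried by this band spends time $1/v$ in each column, so its transverse diffusivity is $1/v$. Staying in the band until time $t$ then has probability about $\exp(-\xi^3/M^2)$. The annealed optimum is $M=\xi$. In a fixed environment, the best band within reach has $M\asymp\log\xi$. When $v$ is of order one, it is elementary to turn this into a lower bound. The predicted profile, however, concerns fixed $\xi$ and $t\to\infty$. In that regime the bias $v$ vanishes, and the transverse diffusivity is produced by the disorder on all smaller scales.

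Optimizing over rare bands is classical for the Matheron--de Marsily model \cite{MdM1980}, in which only the rows are oriented. It gives the shape exponent $4/3$ there \cite{R1989,BGKPR1990}, and large deviation principles for Gaussian shear flows are proved in \cite{CP2001,AC2003}. In those models one coordinate is independent of the environment. For isotropic incompressible flows, Armstrong, Bou-Rabee and Kuusi \cite{ABK2026} proved power-law superdiffusion when the stream matrix has a small Hurst exponent. The Manhattan lattice corresponds to the exponent $1/2$, which is outside their regime. The level lines of its stream function are the curves of corner percolation, studied by Pete \cite{P2008}.

The paper has four further sections. Section \ref{sec:stream} rescales the lattice and expresses the generator through the stream function. Section \ref{sec:level} shows that the Brownian stream function has no family of level curves that is spread too evenly over the plane. In Section \ref{sec:coercive} we deduce the central estimate, Theorem \ref{thm.coercive}: a harmonic function that oscillates by one in a box of side $r$ has energy at least of order $r^{1/2}$ nearby. The link is that the level curves of a harmonic function of small energy must follow those of the stream function. In Section \ref{sec:tails} we apply this estimate on the scale $v^{-2}$ and prove the two theorems.

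The method differs from the chaos expansions of \cite{LTV2018,N2026,BP2026}, and it depends on planarity. Its only model-specific input is the transience theorem of \cite{BP2026}. The idea of replacing molecular ellipticity by a scale-dependent ellipticity constant is that of the coarse-graining theory used in \cite{ABK2026}. Lemma \ref{lem:long} adapts the straight-run argument of Aizenman and Burchard \cite{AB1999}. The counting in Proposition \ref{prop:family} follows the work of Angel, Balka and Peres \cite{ABP2017,BaP2014} on monotone restrictions of random walks and Brownian motion. Section \ref{sec:tails} uses the exponential weights of Davies \cite{D1987} and the logarithmic test function of Moser \cite{M1961}.

\section{The stream function}\label{sec:stream}

In this section we fix the scaling and record two deterministic estimates. They bound the action of the generator on a smooth test function by oscillations on dyadic squares.

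Let $\eps\in\{1,\frac12,\frac14,\dots\}$. Move the vertex $(x,y)$ to the \textit{site} $\eps(x+\frac12,y+\frac12)$ and multiply the jump rates by $\eps^{-3/2}$. Writing $z\to z'$ for directed edges, the generator becomes
\[
Lf(z)=\eps^{-3/2}\sum_{z\to z'}\big(f(z')-f(z)\big).
\]
Each site has mass $\eps^2$, and $\langle\cdot,\cdot\rangle$ and $L^2$ norms of functions on sites refer to this measure. Every site has two incoming edges, so $\langle Lf,1\rangle=0$ for finitely supported $f$. Constants $c,C$ never depend on $\eps$. Until Section \ref{subsec:main}, $X$ denotes the rescaled walk.

Let $W^\eps=(W_1,W_2)$ be the continuous pair that vanishes at $0$ and has slopes $\eps^{-1/2}\omega_i(k)$ on $[k\eps,(k+1)\eps]$. Let $W^0$ be a pair of independent two-sided Brownian motions. The \textit{stream function} and, for $\eps>0$, the velocity are
\[
H(x,y):=W_1(y)-W_2(x),\qquad b(x,y):=(W_1'(y),W_2'(x)).
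\]
The faces of the lattice are centred at the points of $\eps\Z^2$. The value of $H$ at the centre of the face to the left of a directed edge exceeds its value on the right by $\eps^{1/2}$.

Let $\D_r$ be the set of closed dyadic squares of side $r$. For a square $B$, let $sB$ be its concentric dilation by $s$, and put $B^*:=9B$. For a function $f$ on sites, $\hat f$ is its bilinear interpolation. If $B\in\D_r$ and $r\ge\eps$, then $\osc(f,B)$ is the oscillation of $f$ over the sites within sup-distance $\eps/2$ of $B$. It dominates the oscillation of $\hat f$ on $B$, and touching squares share a site. Fix $\alpha:=0.45$, write $[\,\cdot\,]_{\alpha}$ for the H\"older seminorm, and set
\[
\|f\|_B:=\sum_{\eps\le\rho\le r}(\rho/r)^{1+\alpha}\sum_{B'\in\D_\rho,\,B'\subset B}\osc(f,B')\ \ge\ \osc(f,B).
\]
Here and below, sums over scales run over powers of two.

\begin{lemma}\label{lem:flux}
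For $\varphi\in C^1_c(\R^2)$, let $|\nabla\varphi|_\eps$ be the supremum of $|\nabla\varphi|$ within distance $2\eps$. Then
\begin{equation}\label{eq:flux}
\Big|\langle Lf,\varphi\rangle-\int\varphi\,b\cdot\nabla\hat f\Big|\le C\eps^{1/2}\int|\nabla\varphi|_\eps|\nabla\hat f|,\qquad
\int\varphi\,b\cdot\nabla\hat f=\int H\rmd\varphi\wedge\mathrm d\hat f .
\end{equation}
For $B\in\D_r$ with $r\ge\eps$, and every vector field $G\in C^\alpha(B)$,
\begin{equation}\label{eq:young}
\Big|\int_BG\cdot\nabla\hat f\Big|\le Cr\big(\sup|G|+r^\alpha[G]_\alpha\big)\|f\|_B,\qquad
\eps^{1/2}\int_B|\nabla\hat f|\le Cr^{3/2}\|f\|_B .
\end{equation}
\end{lemma}

\begin{proof}
The identity in \eqref{eq:flux} is an integration by parts. Up to the stated error, $\langle Lf,\varphi\rangle$ equals the sum over directed edges $e$ of $\eps^{1/2}\int_e\hat\varphi\rmd\hat f$. Write $\eps^{1/2}$ as the difference of $H$ across $e$ and apply Stokes' theorem on each face. The sum becomes $\int H_{\rm face}\rmd\hat\varphi\wedge\mathrm d\hat f$, where $H_{\rm face}$ is the value of $H$ at the centre of the face. Replace $H_{\rm face}$ by $H$, integrate by parts, and replace $\hat\varphi$ by $\varphi$. Both replacements are within the stated error, since $|b|\le C\eps^{-1/2}$.

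The second bound in \eqref{eq:young} follows from the term $\rho=\eps$ of $\|f\|_B$. For the first, integrate along horizontal or vertical lines and write $G$ as a telescoping sum of its dyadic step approximations, as in Young's integral. Scale $\rho$ contributes at most $C[G]_\alpha\rho^{1+\alpha}\sum_{B'}\osc(f,B')$, and the remainder at scale $\eps$ is at most $C[G]_\alpha\eps^\alpha\int_B|\nabla\hat f|$.
\end{proof}

We also need the energy of a function $u$, resolved according to its levels. For $D\subset\R^2$ let
\begin{align*}
\ell_s(u;D)&:=\eps^{1/2}\sum_{z\to z',\,z\in D}|u(z')-s|\,\mathbf 1_{\{s\text{ lies between }u(z)\text{ and }u(z')\}},\\
\mu_u(D)&:=\eps^{1/2}\sum_{z\to z',\,z\in D}(u(z')-u(z))^2=2\int_\R\ell_s(u;D)\rmd s .
\end{align*}
Taylor's formula gives
\begin{equation}\label{eq:taylor}
\eps^2L[F(u)](z)=\eps^2F'(u(z))Lu(z)+\int_\R F''(s)\,\ell_s(u;\{z\})\rmd s .
\end{equation}
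In particular $\mu_u(\R^2)=-2\langle u,Lu\rangle$ if $u$ has finite support. If $f$ is the truncation of $u$ to an interval $[a,a']$, then each edge $z\to z'$ contributes at least
\begin{equation}\label{eq:edge}
\tfrac12\eps^{1/2}(f(z')-f(z))^2\quad\text{to}\quad\int_a^{a'}\ell_s\rmd s .
\end{equation}

\section{Level sets of the Brownian stream function}\label{sec:level}

This section contains the geometric input. We first show that, around every point, most scales resemble a typical Brownian environment. We use this to prove that level curves of $H$ have box dimension larger than one. Proposition \ref{prop:family} then shows that an ordered family of such curves must crowd together.

\subsection{Good scales}
By a \textit{property} we mean a property of a continuous pair $W$ on a closed rectangle $I\times J$ that depends only on the increments of $W_2$ on $I$ and of $W_1$ on $J$, is translation invariant, and passes to subrectangles. For $z=(x,y)$ and $r>0$, define a pair on $[-16,16]$ by
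\[
W^{z,r}:=r^{-1/2}\big(W_1(y+r\,\cdot)-W_1(y),\ W_2(x+r\,\cdot)-W_2(x)\big).
\]

\begin{lemma}\label{lem:good}
Let $\mathscr P$ be a property that $W^0$ almost surely has on every rectangle. Let $\delta\in(0,1)$ and $A>0$. There are sets $\mathcal G_\eps$ of realizations of $W^\eps$ on $[-16,16]$, for $\eps\in\{0,1,\frac12,\frac14,\dots\}$, such that the following hold.
\begin{itemize}
\item[i.] If $W^{(n)}\in\mathcal G_{\eps_n}$ and $\eps_n\to0$, then $(W^{(n)})$ is bounded in $C^\alpha$. Each uniform limit point has $\mathscr P$ on every rectangle in $[-16,16]^2$ that avoids the two axes.
\item[ii.] Let $z\in\eps\Z^2$, or $z\in\R^2$ if $\eps=0$. Call a dyadic scale $r\ge\eps$ \emph{bad at $z$} if $(W^\eps)^{z,r}\notin\mathcal G_{\eps/r}$. If $2^{-n}\ge\eps$ and $k\ge1$, then
\[
\P\big(\#\{0\le j\le n:2^{-j}\text{ is bad at }z\}\ge\delta n+k\big)\le e^{-A(n+k)} .
\]
\end{itemize}
\end{lemma}

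\begin{proof}
Let $p>0$ be small. For $m\ge0$ let $J_m:=\{2^{-m}\le|s|\le16\}$, and let $Y_m(W)$ consist of the increments of $W$ within the two components of $J_m$. Choose a set $\mathcal C_m$ of such increments, compact in the uniform norm, whose elements have $\mathscr P$ on the four squares of $J_m^2$, and with $\P(Y_m(W^0)\notin\mathcal C_m)\le p^{m+1}$. By Donsker's theorem there are numbers $\eta_m(\eps)$, tending to $\eta_m(0):=0$ as $\eps\to0$, such that
\[
\P\big(\operatorname{dist}(Y_m(W^\eps),\mathcal C_m)>\eta_m(\eps)\big)\le2p^{m+1}.
\]
For $2^{-m}\ge\eps$, let $E_m$ be the union of this event and the event that $W^\eps$ has an increment larger than $K2^{-\alpha m}$ over some dyadic interval of length $2^{-m}$ in $J_m$. For $2^{-m}<\eps$ let $E_m$ be empty. Increments are sub-Gaussian and $\alpha<1/2$, so $\P(E_m)\le3p^{m+1}$ for all $m$ and $\eps$ if $K=K(p)$ is large. Let $\mathcal G_\eps$ be the complement of $\bigcup_mE_m$.

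On $\mathcal G_\eps$ the increment bound holds on all dyadic intervals not adjacent to $0$, including those shorter than $\eps$. Chaining gives the H\"older bound. A limit point has $Y_m\in\mathcal C_m$ for every $m$. This proves (i).

For (ii), let $j_1$ be the first bad index and let $E_{m_1}$ occur at that scale. Let $j_2$ be the first bad index with $j_2\ge j_1+m_1+4$, and so on. There are at most $\sum_i(m_i+4)$ bad indices. For fixed $(j_i,m_i)_i$ the selected events depend on disjoint sets of increments, so they are independent. Hence, for any $A'$ and all sufficiently small $p$, the probability of at least $N$ bad indices is at most
\[
e^{-A'N}\Big(1+\sum_{m\ge0}3p^{m+1}e^{A'(m+4)}\Big)^{n+1}\le2^{n+1}e^{-A'N}.
\]
Take $A'=(A+1)/\delta$.
\end{proof}

\subsection{Length of level curves}
A \textit{continuum} is a compact connected set with more than one point.

\begin{lemma}\label{lem:long}
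There is $\kappa>0$ such that the following holds almost surely for $W^0$. Every continuum on which $H$ is constant meets at least $r^{-1-\kappa}$ squares of $\D_r$, for all sufficiently small $r$.
\end{lemma}

\begin{proof}
Almost surely, $H$ is constant on no line segment. This is clear for segments parallel to an axis. For any other segment, the difference of two local maximum values of $W_1$ would equal such a difference for $W_2$. These two countable families of random variables are independent and have continuous laws, so they share no value.

Apply Lemma \ref{lem:good} to this property, with $\delta=1/10$ and $A=2$. A limit of elements of $\mathcal G_0$ has no segment in a level set. Indeed, a segment contained in an axis could be translated off it. By compactness there is $\eta>0$ with the following property: for $W\in\mathcal G_0$, no unit segment in $[-4,4]^2$ lies in the $\eta$-neighbourhood of a level set. By the Borel--Cantelli lemma, for each bounded region and all large $n$, at most $n/10+1$ of the scales $1,\dots,2^{-n}$ are bad at any point of $2^{-n}\Z^2$ in that region.

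Let $\Gamma$ be a continuum in a level set, of diameter larger than $2\rho_0$, where $\rho_0\le1$ is dyadic. Suppose it meets $N$ squares of $\D_r$, where $r=2^{-n}$ is small. Joining centres of touching squares gives a path of length at most $2Nr$, within distance $2r$ of $\Gamma$, whose endpoints are at least $\rho_0$ apart.

Fix $m=2^q$, with $q$ a large multiple of $4$, and put $\rho_i:=\rho_0m^{-i}$. Let $k$ be maximal with $\rho_k\ge r$. The arc of generation $0$ is the path up to its first exit from the disc of radius $\rho_0$ about its starting point. Cut each arc of generation $i<k$ at its successive first exits from discs of radius $\rho_{i+1}$, and discard the incomplete last piece. The pieces are its children, and there are at least $m$ of them.

Call an arc \textit{straight} if it has exactly $m$ children. For a straight arc, the distances from any of its points to its two endpoints sum to at most $\rho_i(1+3/m)$. The arc and its chord are therefore within Hausdorff distance $C\rho_i/\sqrt m$. If $m$ is large in terms of $\eta$, all scales in $[m^{-1/4}\rho_i,\rho_i]$ are then bad at every point within distance $r$ of the arc.

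Each straight ancestor of an arc of generation $k$ thus yields at least $q/4$ new bad scales at a nearby point of $2^{-n}\Z^2$. For large $n$, at most $4(n/10+1)/q\le k/2$ ancestors are straight. A uniformly random descent therefore reaches any given arc of generation $k$ with probability at most $m^{-k}(1+1/m)^{-k/2}$. The number of such arcs is at least the reciprocal of this, and each has length at least $\rho_k$. Hence $2Nr\ge\rho_0(1+1/m)^{k/2}$. Any $\kappa<\log_2(1+1/m)/(2q)$ works.
\end{proof}

Call a pair $W$ \textit{regular} on a rectangle if the following hold there.
\begin{itemize}
\item[(R1)] $W_1$ and $W_2$ are H\"older continuous of every order less than $1/2$.
\item[(R2)] Every continuum on which $H$ is constant needs at least $cr^{-1-\kappa}$ squares of side $r$ to be covered, for all small $r$. The constant may depend on the continuum.
\item[(R3)] For each $\delta>0$, all small $r$, and all intervals $I$ and $Y$ with $|I|\ge r$ and $|Y|=r^{1/2}$, the set $I\cap W_i^{-1}(Y)$ can be covered by $r^{-\delta}(|I|/r)^{1/2}$ intervals of length $r$, for $i=1,2$.
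\end{itemize}
Almost surely $W^0$ is regular on every rectangle. Only (R3) needs comment. By (R1) it suffices to count the points $s\in I\cap r\Z$ with $W_i(s)\in Y'$, where $|Y'|=r^{1/2-\delta/3}$ and $(I,Y')$ ranges over a family of size polynomial in $1/r$. From any starting value, this count has mean at most $Cr^{-\delta/3}(|I|/r)^{1/2}$. By the Markov property it has an exponential tail on that scale, and the Borel--Cantelli lemma applies.

\subsection{Families of level curves}

\begin{proposition}\label{prop:family}
Let $W$ be regular on $D=I\times J$, let $y_0$ maximize $W_1$ on $J$, and let $\beta\ge1/2$. Suppose that each small dyadic square $B$ meeting $D$ carries an interval $T(B)$, possibly empty, and that
\[
\sum_{B\in\D_r}|T(B)|^2\le Cr^{-\beta}.
\]
Suppose also that for each $s$ in a set of positive measure there is a continuum $\Gamma_s\subset D$ such that:
\begin{itemize}
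\item[(a)] $\Gamma_s$ joins the bottom and the top of $D$, and $H$ is constant on $\Gamma_s$;
\item[(b)] $\Gamma_s$ contains a point $(x(s),y_0)$, where $x(s)$ is monotone in $s$;
\item[(c)] $s\in T(B)$ whenever $\Gamma_s$ meets $B$.
\end{itemize}
Then $\beta\ge\frac12+\kappa$.
\end{proposition}

\begin{proof}
Let $h(s)$ be the value of $H$ on $\Gamma_s$. For $(x,y)\in\Gamma_s$,
\[
W_2(x)=W_1(y)-h(s)\le W_1(y_0)-h(s)=W_2(x(s)).
\]
By (R2), $\Gamma_s$ is not a vertical segment. So $W_2\le W_2(x(s))$ on an interval on at least one side of $x(s)$. Restrict $s$ to a set of positive outer measure on which this side is the same, this interval has length at least some $\rho_0>0$, and the points $x(s)$ are within $\rho_0$ of each other. On this set $W_2(x(s))$ is monotone, and hence so is $h$. A monotone function is differentiable almost everywhere. We may therefore restrict further to a set $\mathcal T$ of positive outer measure on which $h$ is Lipschitz and (R2) holds uniformly for the $\Gamma_s$.

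Let $d_r$ be the number of squares of $\D_r$ meeting $\bigcup_{s\in\mathcal T}\Gamma_s$, and let $V_r$ be the sum of $|T(B)|$ over these squares. By (R2), (c) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:V}
cr^{-1-\kappa}\le V_r\le Cd_r^{1/2}r^{-\beta/2}.
\end{equation}
Let $B\in\D_\rho$ with $\rho\ge r$. On the part of $\bigcup_{s\in\mathcal T}\Gamma_s$ inside $B$, the values of $H$ lie in an interval of length $C|T(B)|$. Apply (R1) and (R3) in each of the $\rho/r$ rows of height $r$ in $B$, and sum over $B$. This gives
\[
d_r\le r^{-o(1)}(\rho/r)^{3/2}\big(d_\rho+r^{-1/2}V_\rho\big).
\]
Let $d:=\limsup_{r\to0}\log d_r/\log(1/r)\le2$. Taking $\rho\asymp r^{1-\theta}$ and using \eqref{eq:V}, we get
\[
d\le\tfrac32\theta+\max\Big\{(1-\theta)d,\ \tfrac12+(1-\theta)\tfrac{d+\beta}2\Big\}\qquad\text{for }0<\theta<1.
\]
If the first term is the maximum for some $\theta$, then $d\le3/2$. Otherwise, letting $\theta\to0$ gives $d\le1+\beta$. So $d\le1+\beta$ in both cases. Since \eqref{eq:V} gives $d\ge2+2\kappa-\beta$, the claim follows.
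\end{proof}

\section{Coercivity estimates}\label{sec:coercive}

In this section we show that, on every scale $r$, the walk has an effective ellipticity constant of order $r^{1/2}$. The proof is an induction on scales, in which Proposition \ref{prop:family} provides the gain. We then extend the estimate to arbitrary functions and to logarithms of positive solutions.

Let $B\in\D_r$ with $r\ge\eps$. Call $(u,a,a')$, where $a<a'$, \textit{admissible} for $B$ if, at the sites of $B^*$,
\[
Lu\ge0\ \text{ where }u>a,\qquad Lu\le0\ \text{ where }u<a'.
\]
This holds if $u$ is harmonic in $B^*$, and it is preserved when $[a,a']$ shrinks. Let $\Psi(B)$ be the least number $\Psi\ge1$ such that, for every admissible triple, the truncation $f$ of $u$ to $[a,a']$ satisfies
\begin{equation}\label{eq:Psi}
\osc(f,B)^2\le\Psi\,r^{-1/2}\int_a^{a'}\ell_s(u;B^*)\rmd s .
\end{equation}
It depends only on the lines meeting $B^*$, and its law depends only on $r/\eps$. Every nearest-neighbour pair is an edge in one direction, so \eqref{eq:edge} gives $\Psi(B)\le C(r/\eps)^{3/2}$. Also, for $r>\eps$,
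\begin{equation}\label{eq:children}
\Psi(B)\le C_*\max\{\Psi(B'):B'\in\D_{r/2},\ B'\subset B\}
\end{equation}
with an absolute constant $C_*\ge1$.

\begin{theorem}\label{thm.coercive}
For every $p<\infty$ there is $C_p<\infty$ such that $\E[\Psi(B)^p]\le C_p$ for all $\eps$ and all dyadic squares $B$ of side at least $\eps$.
\end{theorem}

\subsection{The induction step}
Put $\sigma:=\min\{\kappa/2,1/20\}$ and $\beta:=1/2+\sigma$. Apply Lemma \ref{lem:good} to the property of being regular, with parameters $\delta$ and $A$ to be chosen later. Call $B\in\D_r$ \textit{good} if there is a point of $5B\cap\eps\Z^2$ at which the scale $r$ is not bad.

\begin{lemma}\label{lem:step}
There is $C_0=C_0(\delta,A)$ such that every good $B\in\D_r$ satisfies one of the following. Either $\Psi(B)\le C_0$, or $\Psi(B)\le(\rho/r)^\sigma\Psi(B')$ for some $B'\in\D_\rho$ with $B'\subset3B$ and $\eps\le\rho\le r/2$.
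\end{lemma}

\begin{proof}
Suppose not. After rescaling, we get environments in which $B=[0,1]^2$ is good, $\Psi_n:=\Psi(B)\to\infty$, and $\Psi(B')\le\rho^{-\sigma}\Psi_n$ for all the squares $B'$ above. Then $\eps_n\to0$. We pass to subsequences without further mention. By Lemma \ref{lem:good}, the stream functions $H_n$, normalized by additive constants, are bounded in $C^\alpha(B^*)$ and converge uniformly to some $H$. The limit is regular on all rectangles that avoid one exceptional horizontal line and one exceptional vertical line.

Choose nearly extremal triples in \eqref{eq:Psi}, shrink $[a,a']$ to the range of the truncation on $B$, and normalize. We obtain admissible triples $(u_n,0,1)$ whose truncations $f_n$ satisfy $\osc(f_n,B)=1$, and with
\[
e_n:=\int_0^1\ell_s(u_n;B^*)\rmd s\le2/\Psi_n\to0 .
\]
Applying \eqref{eq:Psi} on the smaller squares gives
\begin{equation}\label{eq:besov}
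\sum_{B'\in\D_\rho,\,B'\subset3B}\osc(f_n,B')^2\le C\rho^{-\beta}\qquad\text{for }\eps_n\le\rho\le1/2 .
\end{equation}
We construct a family of curves that contradicts Proposition \ref{prop:family}.

\smallskip\noindent\textit{Step 1: a rectangle across which $f_n$ changes.}
By \eqref{eq:besov}, $\hat f_n$ is within $C\rho^{(1-\beta)/2}$ of a step function on $\D_\rho$, in both $L^2_yL^\infty_x(3B)$ and $L^2_xL^\infty_y(3B)$. So we may assume that $\hat f_n$ converges uniformly on almost every horizontal and vertical line in $3B$. Discard the two exceptional lines.

The limit is not constant. To see this, start from a site at $B$ where $u_n\ge1$ and follow directed edges along which $u_n$ does not decrease. Some such path leaves $3B$. Otherwise, since $Lu_n\ge0$ there, the maximizers of $u_n$ among the reachable sites would form a finite set closed under all jumps, which is impossible. Likewise, some path with $u_n\le0$ runs from $B$ out of $3B$. Thus $\hat f_n$ takes both values $0$ and $1$ on every contour in $3B$ that surrounds $B$ at a fixed positive distance.

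The limit is therefore nonconstant on one of our lines, say a horizontal one. Use its continuity on that line and on two of the vertical lines. We find a rectangle $D=I\times J$ in the interior of $3B$, avoiding the exceptional lines, and numbers $0<a<a'<1$ with the following property. For large $n$, we have $\hat f_n<a$ on one vertical side of $D$, say the left, and $\hat f_n>a'$ on the other.

\smallskip\noindent\textit{Step 2: level curves.}
For all but countably many $s\in(a,a')$, each set $\{\hat f_n=s\}\cap D$ contains no site and is a finite disjoint union of simple arcs and loops. We consider only such levels. Let $\Gamma_s^n$ be the leftmost of these arcs that joins the bottom and the top of $D$. If $s<s'$, then $\Gamma^n_s$ lies to the left of $\Gamma^n_{s'}$. Hence the levels whose arcs meet a given connected subset of $D$ form an interval.

For a small dyadic square $B'$ meeting $D$, let $T_n(B')$ be the closure of the interval of levels whose arcs meet $3B'\cap D$. Its length is at most the oscillation of $\hat f_n$ on $3B'$. We may assume that $T_n(B')\to T(B')$ for every $B'$. By \eqref{eq:besov}, $\sum_{B'\in\D_\rho}|T(B')|^2\le C\rho^{-\beta}$.

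Let $y_0$ maximize the limit $W_1$ on $J$. The leftmost point of $\Gamma_s^n$ at height $y_0$ is monotone in $s$. By Helly's theorem we may assume that it converges for every $s$. Let $\Gamma_s$ be any Hausdorff limit point of $(\Gamma^n_s)_n$. All hypotheses of Proposition \ref{prop:family} now hold, except possibly that $H$ is constant on $\Gamma_s$.

\smallskip\noindent\textit{Step 3: $H$ is constant on $\Gamma_s$ if $s$ is not an endpoint of any $T(B')$.}
Take distinct $z_1,z_2\in\Gamma_s$ and small dyadic squares $B_k\ni z_k$, with $5B_1$ and $5B_2$ disjoint. There is an interval $S\ni s$ such that, for large $n$, all arcs with levels in $S$ meet both $3B_1$ and $3B_2$. Constants in this step may depend on $B_1$, $B_2$ and $S$.

For an axis-parallel segment $\gamma\subset3B$ put
\[
\Omega_n(\gamma):=\sum_{I'\subset\gamma}|I'|^{0.4}\osc(f_n,B_{I'}).
\]
The sum is over dyadic subintervals $I'$ with $\eps_n\le|I'|\le1/2$, and $B_{I'}$ is the dyadic square of side $|I'|$ containing $I'$. By \eqref{eq:besov}, the mean of $\Omega_n$ over all horizontal or vertical lines is at most $C\sum_\rho\rho^{0.4-\beta/2}\le C$. So we can choose square contours between $3B_k$ and $5B_k$ that contain no site and whose sides have $\Omega_n\le C$.

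Every arc with level in $S$ meets both contours. Hence there is a side $\gamma_k$ of each contour such that all arcs with levels in some interval of length $|S|/16$ meet both $\gamma_1$ and $\gamma_2$. In this interval choose levels $s_0<\dots<s_m$ with gaps at least $c/m$. Let $\gamma_{k,i}\subset\gamma_k\cap D$ be a segment from $\Gamma^n_{s_i}$ to $\Gamma^n_{s_{i+1}}$ that meets these arcs only at its endpoints. For different $i$ these segments have disjoint interiors. We can therefore fix $i$ with
\begin{equation}\label{eq:pigeon}
|\gamma_{k,i}|+\Omega_n(\gamma_{k,i})\le C/m\qquad\text{for }k=1,2 .
\end{equation}

Let $F$ be a smooth function increasing from $0$ to $1$ on the middle third of $[s_i,s_{i+1}]$, with $|F'|\le Cm$ and $|F''|\le Cm^2$. For a path $\gamma$ avoiding the sites, let $\mathcal F(\gamma)$ be the sum of $\pm\eps_n^{1/2}F(u_n(z'))$ over the crossings of $\gamma$ by edges $z\to z'$. The sign is $+$ when the edge crosses from the left of $\gamma$ to its right. If $F$ were identically one, $\mathcal F(\gamma)$ would be the increment of $H_n$ along $\gamma$, up to $C\eps_n^{1/2}$.

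The segments $\gamma_{1,i},\gamma_{2,i}$ and the subarcs of $\Gamma^n_{s_i},\Gamma^n_{s_{i+1}}$ between them form a simple closed curve. Around it, $\mathcal F$ equals $\pm\eps_n^2\sum L[F(u_n)]$, summed over the enclosed sites. By admissibility $F'(u_n)Lu_n=0$, so \eqref{eq:taylor} bounds this by $Cm^2e_n$.

The arc $\Gamma^n_{s_i}$ crosses each edge at most once, and $s_i$ lies between the two values of $u_n$ on such an edge. If $F(u_n(z'))\ne0$, then by \eqref{eq:edge} the edge contributes at least $c\eps_n^{1/2}m^{-2}$ to $e_n$. So $|\mathcal F|\le Cm^2e_n$ on the first subarc. In the same way, on the second subarc $\mathcal F$ equals the increment of $H_n$, up to $Cm^2e_n+C\eps_n^{1/2}$.

It remains to treat $\gamma=\gamma_{k,i}$. Up to $C\eps_n^{1/2}$, the flux $\mathcal F(\gamma)$ is the integral against $\mathrm dH_n$ of a step function whose values are those of $F(f_n)$ at adjacent sites. Split $\gamma$ into maximal dyadic intervals and telescope over scales in each. With \eqref{eq:pigeon}, this gives
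\[
|\mathcal F(\gamma)|\le C(|\gamma|+\eps_n)^\alpha+Cm\sum_{I'\subset\gamma}|I'|^\alpha\osc(f_n,B_{I'})\le Cm^{-0.05}+C\eps_n^\alpha .
\]

Altogether, $H_n$ takes values on $5B_1$ and on $5B_2$ that differ by at most $Cm^{-0.05}+Cm^2e_n+C\eps_n^\alpha$. Let $n\to\infty$ and then $m\to\infty$. We find that $H(5B_1)$ and $H(5B_2)$ intersect. Shrinking the squares gives $H(z_1)=H(z_2)$.

\smallskip
Proposition \ref{prop:family} now yields $\beta\ge1/2+\kappa$, contrary to the choice of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.coercive}]
By scaling, let $B=[0,1]^2$. Construct a chain of squares starting from $B$, using Lemma \ref{lem:step} at good squares and \eqref{eq:children} at the others. Stop at a square of side $\eps$, or when the first alternative of the lemma holds. Suppose that the last square has side $2^{-n}$ and that \eqref{eq:children} was used $N$ times. Then
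\[
\Psi(B)\le C\,C_*^N2^{-\sigma(n-N)}.
\]
A corner $z$ of the last square belongs to $5B'$ for every square $B'$ of the chain. Hence at least $N$ of the scales $1,\dots,2^{-n}$ are bad at $z$.

Let $Z$ be the least nonnegative integer such that, for all $n$ with $2^{-n}\ge\eps$ and all $z\in5B\cap2^{-n}\Z^2$, at most $\delta n+Z$ of these scales are bad at $z$. For $A\ge2$, Lemma \ref{lem:good}.ii and a union bound give $\P(Z>k)\le Ce^{-Ak}$. Choose $\delta$ with $(2^\sigma C_*)^\delta\le2^\sigma$. Then $\Psi(B)\le C(2^\sigma C_*)^Z$. Finally choose $A$ large in terms of $p$.
\end{proof}

\subsection{Green function and general functions}
Let $g_D(z,z')$ be the expected time spent at $z'$ before leaving $D$, divided by $\eps^2$. Let $G_D$ be the corresponding integral operator. For $B\in\D_r$ with $r\ge\eps$, set
\[
\Theta(B):=r^{\alpha-1/2}[W]_{\alpha,B^*}+\max_{\eps\le\rho\le r}\ \max_{B'\in\D_\rho,\,B'\subset B}\Big(\frac\rho r\Big)^{0.01}\Big(\Psi(B')+\rho^{-1/2}\sup_z\|g_{(B')^*}(z,\cdot)\|_{L^2}\Big).
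\]
Here $[W]_{\alpha,B^*}$ is the sum of the seminorms of $W_2$ and $W_1$ on the two sides of $B^*$. Again $\Theta(B)\ge1$ depends only on the lines meeting $B^*$, and its law depends only on $r/\eps$. It is bounded by an absolute constant when $r=\eps$.

\begin{lemma}\label{lem:theta}
All moments of $\Theta(B)$ are bounded uniformly in $\eps$ and $B$. Moreover, if $B\in\D_r$ and $\eps\le r\le1$, then every function $u$ satisfies
\begin{equation}\label{eq:general}
\|u\|_B^2\le C\Theta(B)^2r^{-1/2}\big(\mu_u(B^*)+\|Lu\|^2_{L^2(B^*)}\big).
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{thm.coercive}, scaling and a union bound over subsquares,  the first claim reduces to bounding the moments of $\sup_z\|g_{B^*}(z,\cdot)\|_{L^2}$ for $B=[0,1]^2$.

By \cite[Theorem 1.1]{BP2026}, almost surely the walk is transient from every site. So $g:=g_{\R^2}(\cdot,z')$ is finite. For bounded $D$, apply \eqref{eq:taylor} to $F=(\cdot-s)^+$ and $u=g_D(\cdot,z')$, and sum over all sites. This gives $\ell_s(u;\R^2)\le1$ for almost every $s$. Letting $D\uparrow\R^2$, we get $\int_a^{a'}\ell_s(g;\R^2)\rmd s\le a'-a$.

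Now use \eqref{eq:Psi}, with $[a,a']$ the range of $g$ on the square. We obtain
\[
\osc(g,B')\le\Psi(B')\rho^{-1/2}\qquad\text{for }B'\in\D_\rho\text{ with }z'\notin(B')^* .
\]
By \eqref{eq:edge}, $g$ also changes by at most $2\eps^{-1/2}$ along any edge.

Let $\Xi$ be the supremum of $\Psi(B')\min\{\rho,1/\rho\}^{0.1}$ over $\rho\ge\eps$ and over $B'\in\D_\rho$ within distance $100\max\{\rho,1\}$ of the origin. Its moments are bounded uniformly in $\eps$. Join a site to infinity by a chain with boundedly many squares of each size. This shows that $g$ has a limit at infinity. The limit is $0$, because $E^\omega_zg(X_t)\to0$ and the walk is transient. The same chains give
\[
g(z)\le C\,\Xi\,(|z-z'|+\eps)^{-0.6}\qquad\text{for }z,z'\in B^*.
\]
This bound is square integrable, which proves the first claim.

For \eqref{eq:general}, let $B'\subset B$ have side $\rho$, and put $\Theta':=(r/\rho)^{0.01}\Theta(B)$ and $N:=\|Lu\|_{L^2((B')^*)}$. The function $w:=G_{(B')^*}(Lu)$ satisfies
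\[
|w|\le\Theta'\rho^{1/2}N,\qquad\mu_w(\R^2)=2\langle w,Lu\rangle\le C\Theta'\rho^{3/2}N^2 .
\]
Since $u+w$ is harmonic in $(B')^*$, the bound \eqref{eq:Psi} gives
\[
\osc(u,B')^2\le C\Theta'^2\rho^{-1/2}\big(\mu_u((B')^*)+N^2\big).
\]
Sum over $B'$ using the Cauchy--Schwarz inequality, and then over $\rho$.
\end{proof}

\subsection{Positive solutions}
A \textit{run} is a maximal block of adjacent parallel lines with the same orientation. Almost surely all runs are finite. Each edge lies on a directed rectangle whose number of edges is at most $C$ times the total length of the two runs through its tail. In particular, every site can be reached from every other site.

For $B\in\D_1$, let $\Theta_+(B)$ be the sum of $\Theta(B')$ over the unit squares $B'\subset13B$, plus $\eps$ times the length of the longest run meeting $13B$. All moments of $\Theta_+(B)$ are bounded uniformly in $\eps$.

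We will apply the next lemma to $u(z)=E^\omega_ze^{-\lambda\tau}$, where $\tau$ is the hitting time of a set disjoint from $11B$. Such functions satisfy its hypotheses.

\begin{lemma}\label{lem:log}
Let $B\in\D_1$ and $0\le\lambda\le1$. Let $u>0$ satisfy $u(z')\le3u(z)$ for all edges $z\to z'$, and $Lu=\lambda u$ on $11B$. Put $f:=\log u$, and define measures on sites by
\[
\nu(\{z\}):=\eps^{1/2}\sum_{z\to z'}\big(e^{f(z')-f(z)}-1-f(z')+f(z)\big),\qquad\bar\nu(\{z\}):=\nu(\{z\})+\lambda\eps^2 .
\]
Then
\[
\bar\nu(B^*)\le C\Theta_+(B)^C,\qquad\|f\|_B\le C\Theta_+(B)^C\,\bar\nu(B^*)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\Theta:=\Theta_+(B)$, and write $\Delta$ for the increment along an edge. An edge contributes at least $c\eps^{1/2}\min\{|\Delta f|,|\Delta f|^2\}$ to $\nu$. For $\varphi$ supported in $11B$, the equation gives
\begin{equation}\label{eq:logeq}
\langle Lf,\varphi\rangle=\lambda\langle1,\varphi\rangle-\nu(\varphi).
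\end{equation}

\smallskip\noindent\textit{Step 1.}
We claim the following. Let $B'\in\D_\rho$ with $(B')^*\subset11B$ and $\eps\le\rho\le\max\{\eps,c/\Theta\}$. Then $o:=\osc(f,B')$ satisfies
\begin{equation}\label{eq:logosc}
\min\{o,o^2\}\le C\Theta^2\rho^{-0.51}\,\bar\nu((B')^*).
\end{equation}
This is immediate for $\rho=\eps$. Otherwise let $D:=(B')^*\cap\{u<10\}$ and $w:=\lambda G_Du$. Then
\[
0\le w\le C\lambda\Theta\rho^{1.49}\le\tfrac12,\qquad\mu_w(\R^2)\le C\lambda^2\Theta\rho^{3.49}.
\]
The function $h:=u+w$ is harmonic on $D$. On $(B')^*\setminus D$ it satisfies $h\ge10$ and $Lh\ge0$. So $(h,1,4)$ is admissible for $B'$.

Consider an edge that contributes to $\int_1^4\ell_s(h;(B')^*)\rmd s$. At its head $h\le8$, since a larger value than $4$ there forces the tail to lie in $D$. The range of $u$ on the edge meets $[\frac12,4]$. Its contribution is therefore at most
\[
\eps^{1/2}\min\{|\Delta h|,8\}^2\le C\eps^{1/2}\big(\min\{|\Delta f|,1\}^2+|\Delta w|^2\big).
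\]

Apply this argument to $2^{-k}u$ for each $k\in\Z$. Let $f_k$ be the logarithm of the truncation of $u$ to $[2^k,2^{k+2}]$. Then \eqref{eq:Psi} gives
\[
\osc(f_k,B')^2\le C\Theta\rho^{-0.51}\nu_k+C\lambda^2\Theta^2\rho^{2.98},\qquad\text{where }\sum_k\nu_k\le C\nu((B')^*).
\]
The bound on $\sum_k\nu_k$ holds because each edge is counted for at most $C(1+|\Delta f|)$ values of $k$. If $o\le\log2$, then $o=\osc(f_k,B')$ for some $k$. If $o>\log2$, then at least $co$ values of $k$ have $\osc(f_k,B')\ge\log2$, and for these the last error term can be absorbed. This proves \eqref{eq:logosc}.

\smallskip\noindent\textit{Step 2.}
Consider a family of such squares $B'\in\D_\rho$, and suppose that the union of their enlargements has $\bar\nu$-mass at most $n$. Apply \eqref{eq:logosc} at all scales below $\rho$ and use the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:sublinear}
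\rho\sum_{B'}\|f\|_{B'}\le C\Theta^2\big(\rho^{0.49}n+\rho^{-0.26}n^{1/2}\big).
\end{equation}
Put $n(s):=\bar\nu(sB)$. Let $9\le s<s'\le11$ and $d:=s'-s$. Choose a cutoff $0\le\varphi\le1$ that equals $1$ on $sB$, is supported in $(s+d/2)B$, and has $\|\varphi\|_{C^2}\le Cd^{-2}$. Take $\rho\asymp c(d/\Theta)^{7}$ with $c$ small.

If $\rho\ge\eps$, use \eqref{eq:logeq} and \eqref{eq:flux}, then \eqref{eq:young} on each square of side $\rho$, and then \eqref{eq:sublinear}. We obtain
\[
n(s)\le C+C\Theta^3d^{-2}\big(\rho^{0.49}n(s')+\rho^{-0.26}n(s')^{1/2}\big)\le\tfrac12n(s')+C(\Theta/d)^C .
\]
The final bound also holds if $\rho<\eps$. Indeed, following the directed rectangle through an edge gives $|\Delta f|\le C\Theta/\eps$, so that $n(11)\le C\Theta\eps^{-5/2}$.

Iterate this bound along an increasing sequence in $[9,11]$ whose gaps decrease geometrically, with ratio close to one. We get $n(9)\le C\Theta^C$. Finally apply \eqref{eq:sublinear} to the subsquares of $B$ with $\rho\asymp\max\{\eps,c/\Theta\}$, and use $\|f\|_B\le C\sum_{B'}\|f\|_{B'}$.
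\end{proof}

\section{Bounds for the displacement}\label{sec:tails}

In this section we estimate the probability that the rescaled walk travels a distance $R$ at a speed of order one, uniformly in $\eps\le1/16$. In the original units this corresponds to a speed $v\asymp\eps^{1/2}$, with $R\asymp\xi^3$. Both bounds are governed by bands of $M$ unit rows. Such a band costs $M$ in the environment, and staying in it costs $R/M^2$ for the walk. Throughout, $R$ and $M$ are integers and $\eps\le1/16$.

\subsection{Upper bound}

\begin{proposition}\label{prop:upper}
There are $c,C\in(0,\infty)$ such that the following holds whenever $R\ge C$ and $C\log R\le M\le R^{1/3}$. With probability at least $1-e^{-M/2}$, every site $z\in[-R^2,R^2]^2$ satisfies
\[
P^\omega_z\Big(\sup_{t\le cR}|X_t-z|\ge4R\Big)\le e^{-cR/M^2}.
\]
\end{proposition}

\begin{proof}
By stationarity and a union bound, it suffices to treat the sites of $B_0:=[0,1]^2$, with failure probability $CR^2e^{-M}$.

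\smallskip\noindent\textit{Step 1: partitions of the environment.}
Fix a unit column $I\times\R$. Call a dyadic interval $J$ of length $2^{-j}\in[\eps,1]$ \textit{rough} if some dyadic square $B\subset I\times J$ of side $|J|$ has $\Theta(B)>K2^{j/20}$. Let $q_j$ be the conditional probability of this given $W_2$. It does not depend on the position of $J$. By Lemma \ref{lem:theta}, for large $K$ we have $\E q_j\le10^{-3}16^{-j}$, and no interval of length $\eps$ is rough.

Call the column \textit{calm} if $q_j\le4^{-j}$ for all $j$. This event has probability at least $0.99$, and its range of dependence in $I$ is bounded. So with probability at least $1-Ce^{-cR}$, at least half of the unit columns over each of $[-R,0]$ and $[0,R]$ are calm.

Now condition on $W_2$, and fix a calm column and a \textit{window} $\mathcal J=[kM,(k+1)M]$. The roughness events for intervals of a given length have a bounded range of dependence, counted in intervals, and their expected number in $\mathcal J$ is at most $M$. By an exponential moment bound, with probability at least $1-2e^{-M}$ the window contains at most $C(M+j)$ rough intervals of length $2^{-j}$, for every $j$.

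Partition $\mathcal J$ into the maximal non-rough dyadic intervals $J$ of length at most one. Each $J$ with $|J|<1$ has a rough parent, so
\begin{equation}\label{eq:partition}
\sum_J|J|^{1/4}\le CM .
\end{equation}

We assume that \eqref{eq:partition} holds for all calm columns and all windows in $[-R,R]^2$. We also assume the same statements with the two coordinates exchanged. Finally, for a small $\delta>0$ to be chosen, we assume that $\Theta_+(B)\le e^{\delta M}$ for all unit squares in $[-2R,2R]^2$. By Lemma \ref{lem:theta}, the total failure probability is at most $CR^2e^{-M}$.

\smallskip\noindent\textit{Step 2: a weighted energy identity.}
Let $\tau$ be the exit time from $[-2R,2R]^2$, and let $u(z):=E^\omega_ze^{-\lambda\tau}$, where $0<\lambda\le1$. Let $0<\theta\le1/M$.

Choose a smooth function $\phi_1\ge0$ with $\phi_1(0)=1$, as follows. As $|x|$ increases, $\phi_1$ decreases by a factor $e^{-\theta}$ across the middle half of each calm column over $[-R,R]$. It is cut off to zero on $R+10\le|x|\le R+11$, and it is locally constant elsewhere. Define $\phi_2$ in the same way using calm rows, and let $\phi(x,y):=\phi_1(x)\phi_2(y)$. Away from the cutoff, we may assume that the first two derivatives of $\phi$ are bounded by $C\theta\phi$. By \eqref{eq:taylor},
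\begin{equation}\label{eq:energy}
2\lambda\langle u^2,\phi\rangle+\mu_u(\phi)=\langle L(u^2),\phi\rangle .
\end{equation}

By \eqref{eq:flux}, the right-hand side equals $-\int\widehat{u^2}\,(W_1'\partial_x\phi+W_2'\partial_y\phi)$ plus the error given there. Split both the integral and the error into a part involving $\partial_x\phi$ and a part involving $\partial_y\phi$. By symmetry we consider only the first.

Let $B\in\D_r$ with $\eps\le r\le1$. Integrate by parts in $y$ on $B$, using $W_1$ minus its value at a corner, and apply \eqref{eq:young}. Since $\|u^2\|_B\le2(\sup_B\hat u+\|u\|_B)\|u\|_B$, the contribution of $B$ is at most
\begin{equation}\label{eq:boxflux}
C\,\Theta(B)\,r^{3/2}\,\|\partial_x\phi\|_{C^1(3B)}\Big(\min_B\hat u^2+\|u\|_B^2\Big).
\end{equation}
Where $\max\{|x|,|y|\}\ge R-2M$, the function $\phi$ and its first two derivatives are $O(e^{-\theta R/2})$. Since $u\le1$, we have $\|u\|_B\le\|\log u\|_B$. So by Lemma \ref{lem:log}, the unit squares in that region contribute in total at most
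\[
\mathcal R:=C(Re^{\delta M})^Ce^{-\theta R/2}.
\]

\smallskip\noindent\textit{Step 3: the contribution of a window.}
What remains is covered by rectangles $Q=I\times\mathcal J$, where $I$ is a calm column and $\mathcal J$ is a window. Let $Q^+$ be the neighbourhood of $Q$ of radius $5$ in the sup-norm. On $Q^+$, the function $\phi$ is comparable to a constant $\phi_Q$. Let $\bar\mu$ be the measure with $\bar\mu(\{z\})=\mu_u(\{z\})+\eps^2\lambda^2u(z)^2$.

Tile each $I\times J$ by squares $B$ of side $r_B=|J|$. These satisfy $\Theta(B)\le Kr_B^{-0.05}$, so \eqref{eq:general} gives $\|u\|_B^2\le Cr_B^{-0.6}\bar\mu(B^*)$. Enlarged squares of equal size have bounded overlap. Therefore
\begin{equation}\label{eq:sumB}
\sum_Br_B^{3/4}\|u\|_B^2\le C\bar\mu(Q^+).
\end{equation}

For $x\in I$, the oscillation of $\hat u(x,\cdot)$ on $\mathcal J$ is at most the sum of $\|u\|_B$ over the squares above $x$. By the Cauchy--Schwarz inequality, \eqref{eq:partition} and \eqref{eq:sumB}, the square of this oscillation has integral at most $CM\bar\mu(Q^+)$ over $I$. Hence
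\[
\int_I\sup_{y\in\mathcal J}\hat u(x,y)^2\rmd x\le\frac CM\|u\|^2_{L^2(Q^+)}+CM\bar\mu(Q^+).
\]
By \eqref{eq:boxflux}, the contribution of $Q$ is thus at most
\[
C\theta\phi_Q\Big(\sum_J|J|^{0.45}\int_I\sup_{y\in\mathcal J}\hat u^2\rmd x+\bar\mu(Q^+)\Big)\le C\theta\phi_Q\Big(\|u\|^2_{L^2(Q^+)}+M^2\bar\mu(Q^+)\Big).
\]

\smallskip\noindent\textit{Step 4: conclusion.}
Sum over $Q$. There is a constant $C_1\ge1$ such that the right-hand side of \eqref{eq:energy} is at most
\[
C_1\theta\langle u^2,\phi\rangle+C_1\theta M^2\big(\mu_u(\phi)+\lambda^2\langle u^2,\phi\rangle\big)+\mathcal R .
\]
Choose $\lambda=1/(2M^2)$ and $\theta=\lambda/C_1$. Then $\lambda\langle u^2,\phi\rangle+\mu_u(\phi)\le2\mathcal R$. Together with \eqref{eq:general} on $B_0$, this gives
\[
u\le C(Re^{\delta M})^Ce^{-\theta R/4}\qquad\text{on }B_0.
\]
We have $\theta R\ge M/(2C_1)$. So if $\delta$ is small and $M/\log R$ is large, then $u\le e^{-\theta R/5}$ on $B_0$. Finally,
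\[
P^\omega_z\big(\tau\le R/(10C_1)\big)\le e^{\theta R/10}u(z)\le e^{-\theta R/10}.\qedhere
\]
\end{proof}

\subsection{Lower bound}
Let $o$ be the site that corresponds to the origin. Let $\tau$ be the first time at which the horizontal coordinate of the walk is at least $R/2$.

\begin{proposition}\label{prop:lower}
There is $C<\infty$ such that the following hold.
\begin{itemize}
\item[i.] For $R\ge C$, we have $\P(\tau\le CR)\ge\exp(-CR^{1/3})$.
\item[ii.] With probability tending to one as $R\to\infty$, uniformly in $\eps$, we have $P^\omega_o(\tau\le CR)\ge\exp(-CR/(\log R)^2)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $M\le R^{1/3}$ be a sufficiently large power of two, and let $\lambda:=M^{-2}$. Let $p$ be a large absolute constant.

\smallskip\noindent\textit{Step 1: jets.}
Say that there is a \textit{jet} at height $0$ if
\begin{gather}
|W_1(y)-W_1(0)-y/2|\le M/100\qquad\text{for }|y|\le4M,\label{eq:jet1}\\
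\sum_{k=-2M}^{2M-1}\E\big[\Theta_+([0,1]\times[k,k+1])^p\,\big|\,W_1\big]\le C_pM .\label{eq:jet2}
\end{gather}
Jets at other integer heights are defined by translation. By \eqref{eq:jet1}, the runs of rows that meet $[-3M,3M]$ lie inside $[-4M,4M]$. So the event depends only on the rows in $[-4M,4M]$.

Let $\mathbb Q$ be the law under which the signs of these rows are independent with mean $\eps^{1/2}/2$. Then $\E[(\mathrm d\mathbb Q/\mathrm d\P)^2]\le e^{2M}$. The corresponding density for a bounded number of unit rows is bounded in $L^2$. So the variables $\Theta(B)$, for $B\in\D_1$, have bounded moments under $\mathbb Q$, and so do the rescaled run lengths. The inequalities of Kolmogorov and Markov show that $\mathbb Q(\text{jet})\ge1/2$ if $C_p$ is large. Hence
\begin{equation}\label{eq:jetprob}
\P(\text{jet})\ge\tfrac14e^{-2M}.
\end{equation}
In Steps 2 and 3 we assume that there is a jet at height $0$.

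\smallskip\noindent\textit{Step 2: a test function that follows the jet.}
In each block $[kM^2,(k+1)M^2]$, let $n_k$ be the least $n\ge0$ such that $W_2$ oscillates by at most $M/100$ on each of its $2^n$ equal subintervals. Let $V$ interpolate $W_2$ linearly between the endpoints of these subintervals. Then $|V-W_2|\le M/100$, and $|V'|\le2^{n_k}/M$ on the block. Moreover $\P(n_k>n)\le C2^n\exp(-c2^n)$.

For $B\in\D_1$, let $a_B$ be the supremum of $|V'|$ over the horizontal projection of $13B$, and put $K_B:=\Theta_+(B)+a_B$. All moments of $Ma_B$ are bounded.

Let a bar denote convolution with a fixed smooth probability density supported in $[-1,1]$. Put $\bar H:=\bar W_1(y)-\bar W_2(x)$, let $\bar b$ be its velocity, and define
\[
\zeta(x,y):=M^{-1}\big(\bar H(x,y)-W_1(0)+\bar V(x)\big),\qquad\varphi(x,y):=\chi(x)\,\Phi(\zeta(x,y))\,\mathbf 1_{\{|y|\le2M\}} .
\]
Here $\Phi=\Phi_0^4$, where $0\le\Phi_0\le1$ is a nonzero smooth function supported in $[-\frac12,\frac12]$. The smooth cutoff $0\le\chi\le1$ vanishes outside $[0,R]$ and equals $1$ on $[1,R-1]$. By \eqref{eq:jet1}, $|\zeta-y/(2M)|\le1/20$ for $|y|\le3M$. So $\varphi$ is smooth. Since $\bar b\cdot\nabla\zeta=\bar V'\partial_y\zeta$,
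\begin{equation}\label{eq:transport}
\bar b\cdot\nabla\varphi=\chi'\,\bar W_1'\,\Phi(\zeta)\mathbf 1_{\{|y|\le2M\}}+\bar V'\,\partial_y\varphi .
\end{equation}

\smallskip\noindent\textit{Step 3: the cost of following the jet.}
Fix sites $z_0\in[0,1]^2$, $z_R\in[R-1,R]\times[0,1]$ and $z_*\in[R+99,R+100]\times[0,1]$. Let $u(z):=E^\omega_ze^{-\lambda\tau_*}$, where $\tau_*$ is the hitting time of $z_*$, and let $f:=\log u$.

The \textit{tube squares} are the unit squares in $[0,R]\times[-2M,2M]$. The \textit{end squares} are those in $([-10,10]\cup[R-10,R+210])\times[-2M,2M]$. With a large absolute exponent $q$, put
\[
S:=\sum_{\rm tube}K_B^q\,(M^{-2}+a_B^2),\qquad S':=\sum_{\rm end}K_B^q .
\]
By \eqref{eq:flux} and \eqref{eq:transport},
\[
\langle Lf,\varphi\rangle=-\int_{|y|\le2M}\hat f\chi'\bar W_1'\Phi(\zeta)+\int\varphi\bar V'\partial_y\hat f+\int(H-\bar H)\rmd\varphi\wedge\mathrm d\hat f+O\Big(\eps^{1/2}\int|\nabla\varphi|_\eps|\nabla\hat f|\Big).
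\]

For each $x$, we have $\int_{|y|\le2M}\bar W_1'\Phi(\zeta)\rmd y=c_\Phi M$, where $c_\Phi:=\int\Phi>0$. By Lemma \ref{lem:log}, $f$ oscillates by at most $CS'$ on the first and on the last column of the tube. So the first term equals $c_\Phi M(f(z_R)-f(z_0))+O(S'^2)$.

We estimate the other three terms square by square, using \eqref{eq:young} and Lemma \ref{lem:log}. The end squares contribute $O(S')$. Let $B$ be any other square meeting the $2\eps$-neighbourhood of the support of $\varphi$, and put $m_B:=\sup_{B^*}\Phi_0(\zeta)$. The first two derivatives of $\zeta$ are $O(K_B/M)$ on $B^*$. Hence the contribution of $B$ is at most
\[
Y_B\,m_B^2\,\bar\nu(B^*)^{1/2},\qquad\text{where }Y_B:=CK_B^C(M^{-1}+a_B).
\]
We have $m_B\le\inf_{B^*}\Phi_0(\zeta)+CK_B/M$ and $\bar\nu(B^*)\le CK_B^C$. So this contribution is at most
\[
\frac1{200}\int_{B^*}\varphi\rmd\bar\nu+CK_B^q(M^{-2}+a_B^2).
\]
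The first terms sum to at most $\frac12\bar\nu(\varphi)$. Inserting these estimates in \eqref{eq:logeq}, we obtain
\[
c_\Phi M\big(f(z_R)-f(z_0)\big)\le C\lambda RM+CS+CS'^2 .
\]

Consider the ring of unit squares that meet the boundary of $z_*+[-100,100]^2$. It contains $z_R$, and $f\le f(z_R)+CS'$ on it by Lemma \ref{lem:log}. A walk started to the left of $R/2$ must visit this ring after time $\tau$ and before time $\tau_*$. The strong Markov property gives $u(z)\le E^\omega_z[e^{-\lambda\tau}]\max_{\rm ring}u$ for such starting points $z$. Therefore
\begin{equation}\label{eq:laplace}
-\log E^\omega_ze^{-\lambda\tau}\le f(z_0)-f(z)+C\Big(\frac R{M^2}+\frac{S+S'^2}M+S'\Big).
\end{equation}
For $p$ large, \eqref{eq:jet2}, stationarity in $x$ and H\"older's inequality give
\begin{equation}\label{eq:Smom}
\E[S\,|\,W_1]\le CR/M,\qquad\E[S'^2\,|\,W_1]\le CM^2 .
\end{equation}

\smallskip\noindent\textit{Step 4: conclusion.}
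Suppose that $E^\omega_oe^{-\lambda\tau}\ge e^{-C_2R/M^2}$ for a constant $C_2\ge1$. Since $\lambda=M^{-2}$ and $R\ge M^2$, it follows that
\[
P^\omega_o(\tau\le2C_2R)\ge e^{-C_2R/M^2}-e^{-2C_2R/M^2}\ge\tfrac12e^{-C_2R/M^2}.
\]
So it suffices to bound the right-hand side of \eqref{eq:laplace} by $CR/M^2$.

For (i), take $M\asymp R^{1/3}$ and $z=z_0=o$. Given a jet at height $0$, the required bound holds with conditional probability at least $1/2$, by \eqref{eq:Smom}. Now use \eqref{eq:jetprob}.

For (ii), take $M\asymp\log R$ with $e^{2M}\le R^{1/4}$. Jets on disjoint bands are independent. So with probability $1-o(1)$ there is a jet at some height in $[0,R^{1/2}]$. Apply Step 3 to the lowest such jet, whose position depends only on $W_1$, and take $z=o$.

By Lemma \ref{lem:log}, $|f(z_0)-f(o)|$ is at most $C\sum\Theta_+(B)^C$, summed over the unit squares of $[0,1]\times[0,R^{1/2}+1]$. This sum has mean $O(R^{1/2})$, which is $o(R/M^2)$. By \eqref{eq:Smom}, the terms involving $S'$ are also $o(R/M^2)$ in probability.

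It remains to control $S$. Truncate the rescaled lengths of the runs of columns at $M^2$. With probability $1-o(1)$ this does not change $S$. Given $W_1$, the contributions to $S$ of columns more than $CM^2$ apart are then independent. Each has second moment at most $CM^{-2}$, by \eqref{eq:jet2}. The conditional variance of the truncated sum is thus at most $CR$. Chebyshev's inequality gives $S\le CR/M$ with probability $1-o(1)$.
\end{proof}

\subsection{Proof of the main theorems}\label{subsec:main}

\begin{proof}[Proof of Theorems \ref{thm.annealed} and \ref{thm.quenched}]
We return to the original units, and put $d:=\xi t^{2/3}$ and $X^*_t:=\sup_{s\le t}|X_s|$. Under rescaling, the distance $d$ becomes $\eps d$ and the time $t$ becomes $\eps^{3/2}t$. If $\eps^{1/2}\asymp d/t$, then $\eps d\asymp\xi^3$.

\smallskip\noindent\textit{Upper bounds.}
We may assume that $\xi$ is large. If $d\ge10t$, the Poisson bound on the number of jumps gives $\P(X_t^*\ge d)\le e^{-cd}$. Otherwise, let $\eps$ be the largest power of two with $\eps^{1/2}\le c'd/t$, where $c'$ is small, and let $R:=\lfloor\eps d/4\rfloor$. Then $\eps\le1/16$ and $R\asymp\xi^3$. Also $\eps^{3/2}t\le cR$, where $c$ is the constant of Proposition \ref{prop:upper}.

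That proposition with $M=\lfloor R^{1/3}\rfloor$ gives
\begin{equation}\label{eq:up}
\P(X_t^*\ge\xi t^{2/3})\le Ce^{-c\xi}.
\end{equation}
With $M\asymp\log R$ it gives the following. With probability tending to one as $\xi\to\infty$,
\begin{equation}\label{eq:upq}
\max_{|z|\le3d}P^\omega_z\Big(\sup_{s\le t}|X_s-z|\ge d\Big)\le\exp\big(-c\,\xi^3/(\log\xi)^2\big).
\end{equation}

\smallskip\noindent\textit{Lower bounds for the maximum.}
Let $\eps$ be the least power of two with $\eps^{1/2}\ge C'd/t$, where $C'$ is large, and let $R:=\lceil3\eps d\rceil$. If $1\le\xi\le c_0t^{1/3}$ with $c_0$ small, then $\eps\le1/16$, and $R\asymp\xi^3$ is large. Also $CR\le\eps^{3/2}t$, where $C$ is the constant of Proposition \ref{prop:lower}. That proposition gives
\begin{equation}\label{eq:low}
\P(X_t^*\ge d)\ge e^{-C\xi},\qquad P^\omega_0(X^*_t\ge d)\ge\exp\big(-C\xi^3/(\log\xi)^2\big).
\end{equation}
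The second bound holds with probability tending to one as $\xi\to\infty$.

\smallskip\noindent\textit{Lower bounds at a fixed time.}
Let $\xi\le c_0t^{1/3}/2$. In the quenched case, apply \eqref{eq:low} with $2d$ in place of $d$. Then use the strong Markov property at the first time that $|X|\ge2d$. By \eqref{eq:upq}, the conditional probability that $|X_t|\ge d$ is at least $1/2$. This proves Theorem \ref{thm.quenched}.

In the annealed case, split $[0,kt]$ into $k$ equal intervals. Stationarity of the increments gives
\[
\P(X^*_{kt}\ge2kd)\le k\,\P(|X_t|\ge d)+k\,\P(X_t^*\ge kd).
\]
By \eqref{eq:low}, the left-hand side is at least $\exp(-2Ck^{1/3}\xi)$. By \eqref{eq:up}, the last term is at most $Cke^{-ck\xi}$. For a sufficiently large fixed $k$, the latter is less than half the former for all $\xi\ge1$. Hence $\P(|X_t|\ge d)\ge e^{-C\xi}$ with a larger constant $C$. This proves Theorem \ref{thm.annealed}.
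\end{proof}

\end{document}
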